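\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[sc]{mathpazo}
\usepackage[T1]{fontenc}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\Lambda}
\newcommand{\Co}{\textsl{Co}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\lab}{\langle}
\newcommand{\rab}{\rangle}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spe}{sp}

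\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{sthm}{Theorem}
\numberwithin{equation}{section}

\title{The Mathieu and Conway Groups on O'Grady's Tenfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth projective symplectic variety in characteristic two which lifts to O'Grady's hyperk\"ahler tenfold. We prove that the largest Mathieu group $M_{24}$ and the Conway group $\Co_2$ both act faithfully on it, by symplectic birational transformations that are regular outside codimension two. The second cohomology of the variety affords the $24$-dimensional representation defined by the Leech lattice. Thus the whole group of Mathieu moonshine is realized as a group of symmetries of a moduli space of sheaves on a K3 surface.
\end{abstract}

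\tableofcontents

\section{Introduction}

A K3 surface is a smooth projective surface with a nowhere vanishing $2$-form and no first cohomology. Its total cohomology has dimension $24$. This is also the rank of the Leech lattice $\LL$, whose isometry group is Conway's group $\Co_0$, and the degree of the Mathieu group $M_{24}<\Co_0$. Mukai \cite{Muk88} found that the agreement is no accident: the finite groups of symplectic automorphisms of complex K3 surfaces are the subgroups of $M_{23}$ with at least five orbits on $24$ points.

\subsection{Moonshine and K3 Surfaces}

Moonshine suggests that Mukai's theorem sees only part of a larger symmetry. Eguchi--Ooguri--Tachikawa \cite{EOT} observed representations of all of $M_{24}$ in the elliptic genus of a K3 surface. Duncan--Mack-Crane \cite{DM1} built a super vertex operator algebra $V^{s\natural}$ from $\LL\otimes\CC$, on which $\Co_0$ acts with principal moduli $T^s_g$ for graded traces, and they used it in \cite{DM2} to attach Jacobi forms to derived symmetries of K3 surfaces. One would like to know if there is an object of K3 geometry on which $M_{24}$, or one of Conway's simple groups, really acts.

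Over $\CC$ the natural candidates fall short. The groups that arise from sigma models \cite{GHV}, from derived categories with a stability condition \cite{Huy}, and from deformations of Hilbert schemes \cite{Mon,HM}, all fix a sublattice of rank four in $\LL$. The finite symplectic birational groups of O'Grady's tenfolds are studied in \cite{MM}. In fact $M_{24}$ cannot act faithfully on a projective hyperk\"ahler manifold of any known type, even birationally. It would act faithfully on $H^2$, so it would need $23$ dimensions there, in addition to $H^{2,0}$, $H^{0,2}$ and an invariant big class. But $b_2\leq 24$ for all known types.

Positive characteristic offers more room, because all of $H^2$ can be algebraic. Dolgachev--Keum \cite{DKe} and Kond\=o \cite{Kon} found $M_{11}$ and $M_{22}$ acting on a K3 surface in characteristic $11$, and classification results for K3 surfaces appear in \cite{OS,WZ}. The invariant big class remains, however, so a faithful action of $M_{24}$ on $H^2$ requires $b_2\geq 24$. This excludes K3 surfaces and the deformations of their Hilbert schemes in every characteristic. Among the known types it leaves only the tenfold of O'Grady \cite{OG}, for which $b_2=24$.

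\subsection{The Tenfold in Characteristic Two}

Let $k=\overline{\mathbb{F}}_2$, and let $S$ be the supersingular K3 surface of Artin invariant one over $k$, which was studied by Dolgachev--Kond\=o \cite{DKo}. Our first result provides the variety.

\begin{sthm}[{\bf\ref{thm:Y}}]
The moduli space of stable sheaves on $S$ with rank $2$, $c_1=0$ and $c_2=4$, for a generic polarization, has a smooth projective symplectic compactification $Y$. It lifts to a hyperk\"ahler manifold of O'Grady's ten-dimensional type.
\end{sthm}

Our main result provides the symmetry. Recall that $\Co_2$ is the stabilizer in $\Co_0$ of a minimal vector of $\LL$.

\begin{sthm}[{\bf\ref{thm:main}}]
Let $G$ be $M_{24}$ or $\Co_2$. Then $G$ acts faithfully on $Y$ by birational transformations that preserve the symplectic form. The action is biregular on an open subset whose complement has codimension at least two. For every odd prime $\ell$ there is an isomorphism of $G$-modules
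\begin{gather}\label{eqn:H2}
H^2_{\text{\rm\'et}}(Y,\QQ_\ell)\simeq\LL\otimes\QQ_\ell .
\end{gather}
\end{sthm}

For $M_{24}$ the right-hand side of (\ref{eqn:H2}) is the permutation representation on $24$ points. For both groups, the space from which $V^{s\natural}$ is built is now the cohomology of a variety with that symmetry. In particular, the formula for the functions of Conway moonshine in \cite{DM1} becomes
\begin{gather}
T^s_g(\tau)=q^{-1/2}\prod_{n>0}\det\left(1-q^{n-1/2}g\mid H^2(Y)\right)+\tr\left(g\mid H^2(Y)\right)
\end{gather}
for $g\in G$. To our knowledge, no action of either group on a symplectic variety of hyperk\"ahler type has been found before.

The result has two limits. First, the action is birational. We do not expect a biregular action on a smooth symplectic model, as complex tenfolds of this type have no non-trivial symplectic automorphisms of finite order \cite{GGOV}. Second, we do not construct the Mathieu moonshine module, and it remains to relate $Y$ to the Jacobi forms of that theory.

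The two groups appear together for a reason. The lattice $\Gamma$ of \S\ref{sec:hyp}, which models the N\'eron--Severi group of $Y$, becomes $\LL(-1)\oplus A_2(2)$ upon adding a hyperbolic plane. The squares $4$ and $12$ of the vectors fixed by $\Co_2$ and $M_{24}$ are the two smallest squares in $A_2(2)$, so each group fixes an isotropic vector of the sum. This suggests the question of whether all of $\Co_0$ acts on the derived category of $Y$.

\subsection{Method}

Symplectic varieties in positive characteristic are studied in \cite{FL,Yang}, but the Torelli theorem we would need is not available, and the action of $G$ cannot be lifted to characteristic zero. Instead we lift isometries $\psi$ for which $\psi-1$ has rank at most two. Such an isometry gives a birational map on a lift of $Y$, and we show that the specialization of this map does not depend upon the lift. Any two such isometries lift simultaneously, so the maps conjugate one another correctly. This yields an action of a central extension of a group that contains $G$, and the extension splits over $G$ because its Schur multiplier is trivial.

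Lifting and specializing is a familiar technique, used for instance in \cite{LM,Yang}, and it rests upon \cite{MaMu}. Our construction of $Y$ adapts the desingularization, by degenerations of a matrix algebra, that Seshadri and Nori \cite{Ses} gave for moduli of bundles on a curve. Lemma \ref{lem:factor} is a lattice version of the description of Nikulin involutions as $2$-torsion translations \cite{vGS}.

\subsection{Organization}

The group theory and lattice theory are in \S\ref{sec:gps}. In \S\ref{sec:geo} we discuss lifts of $S$, construct $Y$, and recall the Torelli theorem over $\CC$. We study specialization in \S\ref{sec:spec}, and prove the main theorem in \S\ref{sec:main}. The explicit Leech lattice vectors that we use are recorded in \S\ref{sec:data}.

\section{Groups}\label{sec:gps}

In \S\ref{sec:hyp} we let $G$ act on a hyperbolic lattice. In \S\ref{sec:small} we reduce the construction of a homomorphism from $G$ to a statement about pairs of isometries of small rank.

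\subsection{A Hyperbolic Lattice}\label{sec:hyp}

Write $(\cdot\,,\cdot)$ for the inner product on $\LL$. Throughout, either $G=M_{24}$ and $n=6$, or $G=\Co_2$ and $n=2$. In both cases $G$ is simple, its Schur multiplier is trivial, and its only non-trivial irreducible character of degree at most $24$ has degree $23$ (cf. \cite{atlas}).

In \S\ref{sec:data} we exhibit a primitive vector $u\in\LL$ fixed by $G$, and vectors $v,r\in\LL$, such that
\begin{gather}\label{eqn:gram}
(u,u)=2n,\quad (v,v)=(r,r)=6,\quad (v,r)=3,\quad (u,r)=n,\quad (u,v)=n-2.
\end{gather}
We also exhibit a subgroup $\fS\simeq S_3$ of $G$ that fixes $v$ and $r$, and consists of coordinate permutations with a common fixed point. Its non-trivial elements therefore have cycle shapes $1^82^8$ and $1^63^6$.

Let $\LL_\fS$ be the orthogonal complement of the fixed lattice of $\fS$. It has rank $14$. The corresponding lattice $\LL_a$ for an involution $a\in\fS$ is $E_8(2)$ (cf. \cite{HL}). For an element $c\in\fS$ of order three, $\LL_c$ has rank $12$ and its determinant is a power of $3$.

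Set $m(\lambda):=(\lambda,u)/n$ and define
\begin{gather}
\Gamma:=\{\lambda\in\LL\mid m(\lambda)\in\ZZ\},\qquad
\lab\lambda,\mu\rab:=4m(\lambda)m(\mu)-(\lambda,\mu).
\end{gather}
Let $O^\circ(\Gamma)$ be the group of isometries of $(\Gamma,\lab\cdot\,,\cdot\rab)$ that act trivially on $\Gamma^*/\Gamma$ and preserve each half of the positive cone.

\begin{proposition}\label{prop:Gamma}
The lattice $\Gamma$ is even of signature $(1,23)$, and $G<O^\circ(\Gamma)$. The vectors $\Sigma:=2u+3v$ and $r$ span a sublattice $A$, fixed by $\fS$, with
\begin{gather}\label{eqn:A2}
\lab\Sigma,\Sigma\rab=-6,\qquad\lab\Sigma,r\rab=3,\qquad\lab r,r\rab=-2.
\end{gather}
We have $\Gamma=N\oplus A$, where $N$ is isometric to $\NS(S)$.
\end{proposition}
\begin{proof}
The form is evidently even. It is the negative of the Leech form on $u^\perp$, and $\lab u,u\rab=16-2n>0$. Since $m(u)=2$ and $m(r)=1$, the sublattice $\ZZ u\oplus u^\perp$ has index two in $\Gamma$. So $|\det\Gamma|=2n(16-2n)/4=12$. The group $G$ fixes $u$, and being perfect it acts trivially on the abelian group $\Gamma^*/\Gamma$ of order $12$.

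From (\ref{eqn:gram}) we get $m(\Sigma)=3+n/2$, and hence $\lab\Sigma,\lambda\rab=12m(\lambda)-3(v,\lambda)$ for $\lambda\in\Gamma$. This gives (\ref{eqn:A2}), and shows that $\Sigma/3\in\Gamma^*$. As $A^*=A+\ZZ\Sigma/3$, it follows that $A$ is an orthogonal summand. Its complement $N$ is even of signature $(1,21)$ and determinant $-4$. The signature and Milgram's formula determine the discriminant form, so there is only one such lattice \cite{Nik}, and $\NS(S)$ is one \cite{DKo}.
\end{proof}

Note that $\LL_\fS$ is contained in $N$, with its form negated.

\subsection{Isometries of Small Rank}\label{sec:small}

Call $(\psi-1)\Gamma$ the \emph{support} of an isometry $\psi$. Let $\cT$ be the set of elements of $O^\circ(\Gamma)$ whose support has rank at most two. It is stable under conjugation.

\begin{lemma}\label{lem:factor}
There is a vector $w\in N$ such that every involution in $\fS$ is a product of elements of $\cT$ with supports in the rational span of $\LL_\fS$ and $w$.
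\end{lemma}
\begin{proof}
Fix an involution $a\in\fS$, and write $E\simeq E_8(-2)$ for $\LL_a\subset N$. As $\LL$ is unimodular we have $(1-a)\LL=E$. Since $\LL/\Gamma$ is cyclic, $(1-a)N=(1-a)\Gamma$ is a subgroup of index at most two in $E$, and it contains $2E$. Every hyperplane of $E_8/2E_8$ contains a non-zero isotropic class, and such a class contains eight orthogonal vectors of square $4$. So there are orthogonal $e_1,\dots,e_8\in E$ of square $-8$, congruent modulo $2E$, with $e_1=(1-a)x$ for some $x\in N$.

Put $w_0:=(1+a)x$. It lies in the fixed lattice $N^a$, it pairs evenly with $N^a$, and $\lab w_0,w_0\rab=4\lab x,x\rab+8$ is divisible by $8$. We claim that $w_0+2N^a$ contains a non-zero isotropic vector $w$.

The form on $N/2N$ has rank $20$, so that on $N^a/2N^a$ has rank at least $20-16=4$. Hence $N^a\otimes\ZZ_2$ has a hyperbolic plane as a summand, with standard basis $\epsilon,\epsilon'$ say. The component of $w_0$ in this plane is divisible by two. Replacing it by $2(\epsilon+t\epsilon')$, for suitable $t\in\ZZ_2$, we obtain a $2$-adic solution. Now $N^a$ is indefinite of rank $14$, so it is isotropic over $\QQ$, and the $2$-adic solution can be approximated by a rational isotropic vector. Multiplying by an odd integer proves the claim.

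The vectors $r_i:=(w+e_i)/2$ lie in $N$, are mutually orthogonal, and have square $-2$. The reflections $s_i$ in them belong to $\cT$. The product $\psi:=as_1\cdots s_8$ fixes $w$ and acts trivially on $w^\perp/\QQ w$, so $\psi\in\cT$. Thus $a=\psi s_8\cdots s_1$ has the required form. The other involutions are conjugate to $a$ in $\fS$, and $gw-w\in\LL_\fS$ for $g\in\fS$, so the same $w$ serves for them.
\end{proof}

\begin{proposition}\label{prop:central}
Let $\psi\mapsto f_\psi$ be a map from $\cT$ to a group $\mathcal{B}$ such that
\begin{gather}\label{eqn:conj}
f_\psi f_\chi f_\psi^{-1}=f_{\psi\chi\psi^{-1}}
\end{gather}
for all $\psi,\chi\in\cT$. Then there is a homomorphism $\phi$ from $G$ to the subgroup generated by the $f_\psi$, with the following property. If $a=\psi_1\cdots\psi_i$ and $b=\chi_1\cdots\chi_j$ belong to $G$, with all factors in $\cT$, then
\begin{gather}\label{eqn:comm}
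\phi([a,b])=[f_{\psi_1}\cdots f_{\psi_i},\,f_{\chi_1}\cdots f_{\chi_j}].
\end{gather}
\end{proposition}
\begin{proof}
The group $\Delta$ generated by $\cT$ is normal in $O^\circ(\Gamma)$. It meets the simple group $G$ non-trivially by Lemma \ref{lem:factor}, so it contains $G$.

Let $\widehat\Delta$ be the group with generators indexed by $\cT$ and relations (\ref{eqn:conj}). An element of $\widehat\Delta$ permutes the generators, by conjugation, in the same way that its image in $\Delta$ permutes $\cT$. So $\widehat\Delta\to\Delta$ is a central extension. It splits over $G$, since $G$ is perfect with trivial multiplier. Compose the splitting with $\widehat\Delta\to\mathcal{B}$ to define $\phi$. Then (\ref{eqn:comm}) holds because a commutator in a central extension does not depend upon the choice of lifts.
\end{proof}

\section{Geometry}\label{sec:geo}

In \S\ref{sec:lifts} we show that sublattices of $\NS(S)$ lift to characteristic zero. We construct $Y$, together with its lifts, in \S\ref{sec:cnstn}. The facts we need from complex geometry are in \S\ref{sec:torelli}.

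\subsection{Lifts}\label{sec:lifts}

Identify $N$ with $\NS(S)$, and fix an ample class $H$ which is \emph{generic}, meaning that it is not orthogonal to any vector of square $-4$. Let $W$ be the ring of Witt vectors of $k$.

Let $P\subset N$ be a primitive sublattice of rank $\rho$ containing $H$. By \cite{Del}, the universal deformation ring $R_P$ of $S$ together with the line bundles in $P$ is the quotient of $W[[t_1,\dots,t_{20}]]$ by $\rho$ equations. It carries a projective family $\cS\to Z_P:=\Spec R_P$. A \emph{lift of $P$} is a local $W$-homomorphism $R_P\to\fo$, where $\fo$ is the ring of integers in a finite extension of $W[1/2]$. We enlarge $\fo$ freely. A lift of $P$ is also a lift of any smaller such lattice.

\begin{lemma}\label{lem:lifts}
If $\rho\leq5$ then $R_P$ is a normal domain, flat over $W$, and so $P$ has a lift. If $\rho\leq16$ and $P\supset\LL_\fS$ then $P$ has a lift.
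\end{lemma}
\begin{proof}
The ring $R_P$ is the completion of a local ring on the moduli stack of $P$-polarized K3 surfaces. By excellence we may argue on the spectrum $Z$ of that local ring. The lattice $P$ is primitive in the Picard group of every geometric fiber, as these groups embed in $N$.

For a K3 surface in characteristic zero, or of finite height, the first Chern classes of a basis of the Picard group are linearly independent in $H^1(\Omega^1)$ (cf. \cite{vdGK,LM}). At such points $Z$ is smooth over $W$, of relative dimension $20-\rho$.

Any other geometric fiber has Picard number $22$ \cite{KM,IIK}. Its N\'eron--Severi lattice has discriminant group $(\ZZ/2)^{2\sigma}$, for some $\sigma\leq10$ \cite{Art,RS}. This lattice spans a submodule of colength $\sigma$ in crystalline cohomology, hence a subspace of dimension at least $22-\sigma$ in de Rham cohomology, and of dimension at least $21-\sigma$ in $H^1(\Omega^1)$. If the fiber lies over the generic point of an integral subscheme $T\subset Z$, then this subspace annihilates the generic tangent space of $T$. So
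\begin{gather}\label{eqn:ss}
\dim T\leq\sigma-1\leq9.
\end{gather}

Suppose that $\rho\leq5$. Every component of the special fiber of $Z$ has dimension at least $15$, so $Z$ is smooth over $W$ at its generic point, by (\ref{eqn:ss}). Hence $Z$ is a flat complete intersection which is regular in codimension one, and so it is normal.

Now suppose that $\rho\leq16$ and $P\supset\LL_\fS$. If $Z$ has no point in characteristic zero, then a component $T$ of $Z$ is generically supersingular. We have $\dim T\geq21-\rho\geq5$, so $\sigma\geq6$. The generic N\'eron--Severi lattice then has rank $22-2\sigma\leq10$ modulo two. This is impossible, because it contains $\LL_c$, which has rank $12$ and odd determinant.
\end{proof}

\subsection{Construction}\label{sec:cnstn}

Take $P$ to be the primitive lattice of rank one containing $H$, and write $R=R_P$ and $Z=Z_P$. Let $\cM\to Z$ be the projective moduli space \cite{Lan} of Gieseker $H$-semistable sheaves with rank $2$, $c_1=0$ and $c_2=4$ on the fibers of $\cS$. The stable locus $\cM^s$ is smooth of relative dimension $10$, and carries Mukai's relative symplectic form \cite{Muk84}. It meets every fiber, since the kernel of a general map from $\cO^{\oplus2}$ onto the structure sheaf of four points is stable. Write $I_\xi$ for the ideal sheaf of a subscheme $\xi$ of length two.

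\begin{lemma}\label{lem:walls}
On any geometric fiber of $\cS$, a strictly $H$-semistable sheaf of this type has two stable factors, $I_\xi$ and $I_{\xi'}$. If $H'$ is another generic ample class, then the $H$-stable sheaves that are not $H'$-stable form a family of dimension at most $5$.
\end{lemma}
\begin{proof}
A saturated subsheaf of rank one in $E$ gives an exact sequence $0\to L\otimes I\to E\to L^{-1}\otimes I'\to0$, where $I$ and $I'$ are ideal sheaves whose colengths add up to $4+L^2$. If $L$ is trivial then the polarization plays no role in whether $L\otimes I$ destabilizes.

Suppose that $L$ is non-trivial, and that $L\cdot H\leq0\leq L\cdot H'$. Then $L^2<0$ by the Hodge index theorem. No non-zero multiple of $L$ is effective, so $L^2\neq-2$. Thus $L^2=-4$, and $I$ and $I'$ are trivial. Taking $H'=H$ contradicts genericity, which proves the first statement. In general there are finitely many such $L$, and $h^1(L^{\otimes2})=6$ by Riemann--Roch. This proves the second.
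\end{proof}

\begin{theorem}\label{thm:Y}
There is a smooth projective morphism $\cY\to Z$, with geometrically connected fibers, such that $\cY$ contains $\cM^s$ as an open subscheme and the following hold.
\begin{enumerate}
\item Mukai's form extends to a relative symplectic form on $\cY$.
\item In each geometric fiber, the complement of $\cM^s$ has at most one component of codimension one.
\item The geometric fibers in characteristic zero are hyperk\"ahler manifolds, isomorphic in codimension one to O'Grady's resolutions of the fibers of $\cM$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1: the definition.} Set $V(F):=H^0(F\otimes H^\nu)$, with $\nu$ so large that all the $I_\xi$, and all the sheaves in $\cM$, have no higher cohomology after this twist. Put $d:=\dim V(I_\xi)$.

Consider pairs $(F,s)$, where $F$ is semistable with the numerical class of $I_\xi^{\oplus4d}$, and $s\in V(F)$ lies in no proper subsheaf with the same reduced Hilbert polynomial. These are stable pairs in the sense of \cite{JS}, and they have a fine projective moduli scheme over $Z$. Indeed, the lines in $V(F)$ form a projective scheme over the semistable locus of the usual Quot scheme. For a small relative polarization the Hilbert--Mumford criterion is precisely the condition on $s$, and the pairs have no automorphisms. The quotient exists over $R$ by \cite{Ses2,Lan}.

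A sheaf $E$ in $\cM^s$ gives the pair $E\otimes V(E)^*$, with its tautological section. Define $\cY$ to be the reduced closure of the image of $\cM^s$. It is integral, since the geometric generic fiber of $\cM^s$ is irreducible \cite{OG}. At each of its points, $F$ has the stable factors of $E^{\oplus2d}$, for some $E$ in $\cM$.

Let $\cO$ be the completed local ring of $\cY$ at a closed point $(F_0,s_0)$. It is reduced, and its components have dimension $\dim R+10$. So to prove smoothness it suffices to show that $\cO$ is topologically generated over $R$ by ten elements.

\emph{Step 2: a quaternion algebra.} The coherent sheaves on $\cS$ that are iterated extensions of the stable factors of $F_0$ form an abelian category of finite length, on which $V$ is exact and faithful. By \cite{Gab}, $V$ identifies it with the category of finite length modules over a complete $R$-algebra $\mathcal{A}'$. The condition on $s_0$ says that it generates $V(F_0)$.

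Let $\mathcal{F}$ be the universal sheaf over $\cO$. Then $V(\mathcal{F})$ is free of rank $4d^2$ over $\cO$, and cyclic over $\mathcal{A}'\widehat\otimes\cO$. Its endomorphism ring is $\End\mathcal{F}$, by the theorem on formal functions, and this is generically central simple of degree $2d$. So the image $B'$ of $\mathcal{A}'\widehat\otimes\cO$ in $\End_\cO V(\mathcal{F})$ has generic rank at most $4d^2$. It follows that $b\mapsto bs$ is an isomorphism $B'\to V(\mathcal{F})$, and that $B'$ is generically central simple.

The quotient $\mathcal{A}'\widehat\otimes\cO\to B'$ determines the universal pair. Consequently,
\begin{quote}
$(*)$ if this quotient is defined over a complete local $R$-subalgebra of $\cO$, then that subalgebra is $\cO$.
\end{quote}

If $F_0$ has a stable factor $E$ of rank two, then $B'=M_{2d}(\cO)$, and $(*)$ shows that $\cO$ is a quotient of the deformation ring of $E$. So $\cY$ coincides with $\cM^s$ along this open locus.

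Otherwise the factors are $E_1=I_\xi$ and $E_2=I_{\xi'}$, possibly equal. Then $\mathcal{A}'=M_d(\mathcal{A})$ with $\mathcal{A}$ basic, and $B'=M_d(B)$, where $B$ is free of rank four and generically a quaternion algebra. The algebra $\mathcal{A}$ is a quotient of the completed path algebra over $R$ of the $\Ext^1$-quiver of the factors. We will use a relation $\varrho$ at the vertex $E_1$, with two properties.
\begin{itemize}
\item[(a)] Modulo $\fm_R$ it begins in degree two, with the tensor dual to the Yoneda product from $\Ext^1\otimes\Ext^1$ to $\Ext^2(E_1,E_1)\simeq k$. This tensor is non-degenerate by Serre duality.
\item[(b)] It vanishes when we kill the other vertex, if there is one, and make the four loops at $E_1$ commute.
\end{itemize}
The existence of a relation with property (a) is the usual description of quadratic relations by Yoneda products. Every relation has property (b), because the resulting quotient of $\mathcal{A}$ is the deformation ring of $I_\xi$, and this is a power series ring in four variables by the smoothness of the Hilbert scheme.

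\emph{Step 3: distinct factors.} Suppose that $\xi\neq\xi'$. The quiver has four loops at each vertex, arrows $\alpha_1,\alpha_2$ one way, and arrows $\beta_1,\beta_2$ the other way. We may take the part of the tensor in (a) that involves these arrows to be $\alpha_1\beta_1+\alpha_2\beta_2$.

The vertex idempotents $\epsilon_1,\epsilon_2$ split $B$ into four free modules of rank one. Choose generators $\theta,\theta'$ of the off-diagonal ones. Then $\theta\theta'=t\epsilon_1$ and $\theta'\theta=t\epsilon_2$, for a non-zero-divisor $t\in\fm_\cO$. The loops map to eight elements of $\fm_\cO$. After a change of dual bases we may assume that $\alpha_1\mapsto\theta$ and $\alpha_2\mapsto a\theta$, with $a\in\fm_\cO$.

By (b) the image of $\varrho$ is formally divisible by $t$, and we may cancel $t$. Reducing the result modulo $\fm_\cO$ shows that $\beta_1\mapsto b\theta'$ with $b\in\fm_\cO$. So we may assume that $\beta_2\mapsto\theta'$. The equation now says that $a+b$ equals a power series in the ideal generated by $\fm_R$, $t$ and the loops. This eliminates $b$. By $(*)$, the ring $\cO$ is generated by $t$, $a$ and the eight loops.

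We see also that the points of $\cY$ with these factors are among those parameterized by a projective line, namely the choice of $(\alpha_1:\alpha_2)$.

\emph{Step 4: equal factors.} Suppose that $\xi=\xi'$. Then $\mathcal{A}$ has generators $x_1,\dots,x_4$. By (b), $\varrho$ is a convergent sum of terms $p[x_i,x_j]q$, where $p$ and $q$ are scalar multiples of monomials. By (a), the residues $\omega_{ij}$ of the coefficients of the $[x_i,x_j]$ form a non-degenerate alternating matrix.

Choose a generator $\det$ of the alternating trilinear forms on $B/\cO$. The reduced trace of $[b,b']b''$ is such a form, over the total ring of fractions. So it equals $D\det(b,b',b'')$ for a scalar $D$, which is invertible in that ring since $B$ is generically a quaternion algebra. Taking the reduced trace of $\varrho b$ and dividing by $D$ we obtain
\begin{gather}\label{eqn:e}
e(b):=\sum\det(x_i,x_j,qbp)=0\qquad\text{for all }b\in B.
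\end{gather}

Let $\fn$ be the radical of $B\otimes k$. If $1,x$ is part of a basis of $B$, then $x$ satisfies a quadratic equation over $\cO$. So $B\otimes k$ is not generated by one element, and $\dim\fn/\fn^2$ is $2$ or $3$. If it is $3$ then $\fn^2=0$, and we may assume that $x_1,x_2,x_3$ is a basis of $\fn$ and that $x_4$ vanishes in $B\otimes k$. Then (\ref{eqn:e}) gives $\omega_{12}=\omega_{13}=\omega_{23}=0$, which contradicts non-degeneracy.

So we may assume that $x=x_1$ and $y=x_2$ generate $\fn$, and that $x_3,x_4\in\fn^2$. Then $1,x,y,xy$ is a basis of $B$, and the multiplication is determined by relations
\begin{gather}\label{eqn:quat}
x^2=t_1x-n_1,\qquad y^2=t_2y-n_2,\qquad xy+yx=t_2x+t_1y-n_3,
\end{gather}
with $t_i,n_i\in\fm_\cO$. Normalize $\det(x,y,xy)=1$. The equation $e(xy)=0$ gives $\omega_{12}=0$. So after a linear change of generators the quadratic part of $\varrho$ is $[x_1,x_3]+[x_2,x_4]$, modulo $\fm_R$. Write
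\begin{gather}
x_3=a_0+a_1x+a_2y+a_3xy,\qquad x_4=b_0+b_1x+b_2y+b_3xy.
\end{gather}
Subtracting multiples of $x_1x_2$ from $x_3$ and $x_4$, we may assume that all the $a_i$ and $b_i$ lie in $\fm_\cO$. By $(*)$ these eight elements, with the five in (\ref{eqn:quat}), generate $\cO$.

Regard the thirteen generators as indeterminates, so that (\ref{eqn:quat}) defines a free algebra of rank four, and $e(x)$, $e(y)$, $e(xy)$ become power series. Assign weights so that every $x_i$ is homogeneous of weight one. Then $a_1,a_2,b_1,b_2$ have weight $0$, the weight of $a_3$ and $b_3$ is $-1$, and the other indeterminates have positive weight. A term of degree $j$ in $\varrho$ contributes in weight $j-3$ to $e(x)$ and $e(y)$, and in weight $j-2$ to $e(xy)$. Hence, modulo $\fm_R$,
\begin{gather}\label{eqn:lin}
e(x)=b_3+\cdots,\qquad e(y)=-a_3+\cdots,\qquad e(xy)=a_2-b_1+\cdots,
\end{gather}
where the omitted terms have weight at least $0$, $0$ and $1$, respectively. The three linear parts are therefore independent. So the three equations eliminate $a_3$, $b_3$ and $a_2$, and $\cO$ is generated by ten elements.

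By (\ref{eqn:lin}), a point of $\cY$ with these factors is determined by the plane spanned by $x_3$ and $x_4$. That plane satisfies the one condition $\omega_{12}=0$, so these points form a family of dimension at most three.

\emph{Step 5: conclusion.} We have shown that $\cY$ is smooth over $Z$. Its fibers are geometrically connected because the generic one is, so $\cM^s$ is dense in each of them. Steps 2--4 apply equally with $R$ replaced by the field of definition of a geometric fiber. So the complement of $\cM^s$ in a fiber is covered by an irreducible family of dimension $8+1$ and a family of dimension at most $4+3$. This proves the second statement.

In characteristic zero the fiber of $\cM$ is normal, with a transversal $A_1$ singularity along the locus $\xi\neq\xi'$ (cf. \cite{OG,LS}). The fiber of $\cY$ maps to it, and is a resolution with a single exceptional divisor, whose general fiber is irreducible. So it is the minimal resolution at the generic point of the singular locus. Hence it is crepant, Mukai's form extends to a symplectic form on it, and the third statement follows.

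Finally, Mukai's form is now symplectic on the union of $\cM^s$ and the generic fiber of $\cY$. The complement of this union has codimension at least two in the normal scheme $\cY$. So the form extends, and its Pfaffian is a unit.
\end{proof}

Let $Y$ be the closed fiber of $\cY$. It is simply connected with $b_2=24$, by specialization. By Lemma \ref{lem:walls} its birational type does not depend upon $H$. A birational map between smooth projective varieties with trivial canonical bundle is an isomorphism in codimension one, in any characteristic, since it preserves a volume form up to scale. So $\Bir(Y)$ acts on $\NS(Y)$ and on $H^2_{\text{\'et}}(Y,\QQ_\ell)$, and these actions do not depend upon $H$ either. For general $P$ we write $\cY$ also for the pullback to $Z_P$.

\subsection{The Torelli Theorem}\label{sec:torelli}

Let $X$ be a complex projective manifold of O'Grady's ten-dimensional type, and equip $H^2(X,\ZZ)$ with the Beauville--Bogomolov form. Let $\operatorname{Hdg}(X)$ be the group of Hodge isometries that preserve the orientation of positive three-planes. Let $\cW(X)$ be the subgroup generated by reflections in prime exceptional divisors. We use the following three results.
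\begin{itemize}
\item Every element of $\operatorname{Hdg}(X)$ is a monodromy operator \cite{Ono}.
\item Bimeromorphic maps of a manifold of this type act faithfully on $H^2$ \cite{MW}.
\item The group of Hodge monodromy operators is the semidirect product of the normal subgroup $\cW(X)$ with the image of $\Bir(X)$ \cite[Theorem 6.18]{Mar}.
\end{itemize}
Together they define a homomorphism
\begin{gather}
\beta_X:\operatorname{Hdg}(X)\to\Bir(X),
\end{gather}
where $\beta_X(\gamma)$ is the unique birational map whose action on $H^2$ lies in $\cW(X)\gamma$. The group $\cW(X)$ can jump in families, so we need the next lemma.

\begin{lemma}\label{lem:cont}
Let $\mathcal{X}\to T$ be a smooth projective family of such manifolds over an irreducible complex variety, and let $\gamma$ be a flat family of elements of $\operatorname{Hdg}(X_t)$. Let $f$ be a birational self-map of $\mathcal{X}$ over $T$ which is a local isomorphism at the generic point of each fiber. If $f_t=\beta_{X_t}(\gamma)$ for very general $t$, then this holds for all $t$.
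\end{lemma}
\begin{proof}
Fix a fiber $X$. By the local Torelli theorem $\gamma$ acts on the germ $\Def(X)$. We claim that this action is covered by a bimeromorphic self-map $\Phi$ of the Kuranishi family, which induces $\gamma$ between very general fibers, and which is a local isomorphism at a general point of $X$, restricting there to $\beta_X(\gamma)$.

Let $X\to\overline X$ be a projective birational contraction. Then there is a finite map $\Def(X)\to\Def(\overline X)$, covered by a map of universal families which is an isomorphism on general fibers \cite{Nam1}. It is Galois, and the Galois group acts on $H^2$ as the group generated by reflections in the contracted divisors \cite{Mar2}.

Applying this to small contractions proves the claim for flops. So it holds when $\gamma$ is induced by a birational map, since such a map is a composition of flops between smooth models \cite{Kaw,Nam2}. Any prime exceptional divisor can be contracted after flops \cite{Dru}. The Galois involution then proves the claim for its reflection, and restricts to the identity on $X$. These two kinds of elements generate $\operatorname{Hdg}(X)$, and the claim is compatible with composition, so it holds in general.

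By faithfulness on $H^2$, the map $\Phi$ is determined by $\gamma$. The Kuranishi family is universal at nearby points, so uniqueness implies that $\Phi$ restricts to $\beta_{X_t}(\gamma)$ on every nearby fiber $X_t$ of $\mathcal{X}$. Hence $\Phi$ and $f$ agree on very general nearby fibers, and therefore also on $X$.
\end{proof}

Now let $z$ be a geometric point of $Z_P$ in characteristic zero, whose field we identify with $\CC$. By \cite{Rap,PR} the Donaldson map $\mu$ gives a Hodge isometry
\begin{gather}\label{eqn:Rap}
H^2(Y_z,\ZZ)\simeq H^2(S_z,\ZZ)\oplus A.
\end{gather}
Here $\Sigma$ corresponds to the exceptional divisor, and $r$ to the closure of the locus of stable sheaves that are not locally free. Their Gram matrix is (\ref{eqn:A2}). Thus $L:=P\oplus A$ is a sublattice both of $\Gamma$ and of $\NS(Y_z)$.

Let $O_P$ be the group of $\psi\in O^\circ(\Gamma)$ with support in $L$. For such a $\psi$ we have $(\psi-1)\Gamma^*\subset L$, and $\Gamma^*\to L^*$ is surjective, as $L$ is primitive. So $\psi$ acts trivially on $L^*/L$, and extends to an element of $\operatorname{Hdg}(Y_z)$ which is the identity on $L^\perp$. Applying $\beta_{Y_z}$ we obtain a homomorphism
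\begin{gather}
\beta_z:O_P\to\Bir(Y_z).
\end{gather}
Its image preserves the symplectic form. The map $\beta_z(\psi)$ is characterized by its action on $\ell$-adic cohomology, so it does not depend upon the identification with $\CC$. It is also unchanged if $P$ is replaced by a smaller lattice with $\psi\in O_P$.

\section{Symmetry}

In \S\ref{sec:spec} we attach a birational transformation of $Y$ to each element of $\cT$. In \S\ref{sec:main} we assemble these into an action of $G$, and show that it is faithful.

\subsection{Specialization}\label{sec:spec}

We first recall the argument of \cite{MaMu}, in the form that we need. Let $\fo$ be a discrete valuation ring over $Z_P$, let $\Omega$ be a relative volume form on $\cY_\fo$, and let $f$ be a birational self-map of the generic fiber. Then $f^*\Omega=\lambda\Omega$ for a scalar $\lambda$. By properness $f$ is defined at the generic point of the special fiber, so $\lambda\in\fo$. The same holds for $f^{-1}$, so $\lambda$ is a unit. Therefore $f$ is \'etale, and hence a local isomorphism, at that point. Restriction to the special fiber thus defines a homomorphism $\spe$ of birational groups.

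\begin{proposition}\label{prop:indep}
For each $\psi\in\cT$ there is a symplectic $f_\psi\in\Bir(Y)$ with the following property. If $\psi\in O_P$, and $z$ is the geometric generic point of any lift of $P$, then $\spe(\beta_z(\psi))=f_\psi$.
\end{proposition}
\begin{proof}
We may take $P$ to be the smallest primitive lattice containing $H$ and the projection to $N$ of the support of $\psi$. Its rank is at most three. By Lemma \ref{lem:lifts} the scheme $Z_P$ is integral, with geometric generic point $\eta$ in characteristic zero.

The graph of $\beta_\eta(\psi)$ defines a point of the relative Hilbert scheme of $\cY\times_{Z_P}\cY$. Let $Z'$ be its closure. Then $Z'$ is integral, and is projective and surjective over $Z_P$. Its closed fiber is connected, because $R_P$ is a complete local ring.

Each point of $Z'$ is the center of a discrete valuation of its function field. By the remarks above, in every fiber the two projections from the universal subscheme are isomorphisms over the generic point. By flatness the universal subscheme therefore defines a birational self-map $f$ of $\cY_{Z'}$ which is a local isomorphism at the generic point of every fiber.

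We claim that $f_t\in\Bir(Y)$ is the same for all $k$-points $t$ of the closed fiber of $Z'$. By connectedness it suffices to check this along a smooth connected curve $C$ mapping to that fiber. Let $\mathcal{L}$ be ample on $Y$. For all but finitely many $t\in C$, the line bundle $f_t^*\mathcal{L}$ is the restriction of one line bundle on $C\times Y$. Since $b_1(Y)=0$, these restrictions are all isomorphic. For two such points $t$ and $t'$, the map $f_tf_{t'}^{-1}$ is an isomorphism in codimension one that preserves $\mathcal{L}$, so it is an automorphism of $(Y,\mathcal{L})$.

These automorphisms form a linear algebraic group. It is finite, for otherwise it would contain $\mathbb{G}_a$ or $\mathbb{G}_m$, and $Y$ would be ruled, which is impossible for a variety with a volume form. So $f_t$ takes one value for infinitely many $t$. Hence the rational map $C\times Y\dashrightarrow Y$ is independent of $t$. This proves the claim, and we define $f_\psi$ to be the common value.

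Now consider a lift $\Spec\fo\to Z_P$. After enlarging $\fo$ it factors through $Z'$. Let $z'$ be the resulting geometric point of $Z'$ in characteristic zero. Near $z'$ the family, the map $f$ and the line bundles in $L$ descend to a finitely generated $\QQ$-algebra. So Lemma \ref{lem:cont} applies, and shows that $f_{z'}=\beta_z(\psi)$. By construction $f_{z'}$ specializes to $f_t$, for some $t$ in the closed fiber. Thus $\spe(\beta_z(\psi))=f_\psi$. In particular, $f_\psi$ preserves the symplectic form.
\end{proof}

\subsection{The Action}\label{sec:main}

We now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $G$ be $M_{24}$ or $\Co_2$. Then $G$ acts faithfully on $Y$ by birational transformations that preserve the symplectic form. The action is biregular on an open subset whose complement has codimension at least two. For every odd prime $\ell$ we have $H^2_{\text{\rm\'et}}(Y,\QQ_\ell)\simeq\LL\otimes\QQ_\ell$ as $G$-modules.
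\end{theorem}
\begin{proof}
We are free to choose the identification $N\simeq\NS(S)$ and the generic class $H$. Take $H_0\in N^\fS$ of positive square, so general that every vector of square $-2$ or $-4$ orthogonal to it lies in $\LL_\fS$. As $\LL$ has no roots, no vector of square $-2$ is orthogonal to $H_0$. So we may choose the identification to make $H_0$ ample. Let $H$ be the sum of a general element of $\LL_\fS$ and a large multiple of $H_0$. It is ample and generic.

Let $\psi,\chi\in\cT$. There is a $P$ of rank at most five such that $O_P$ contains both, and it has a lift by Lemma \ref{lem:lifts}. For this lift $\spe\circ\beta_z$ is a homomorphism $O_P\to\Bir(Y)$. By Proposition \ref{prop:indep} it sends $\psi$, $\chi$ and $\psi\chi\psi^{-1}$ to $f_\psi$, $f_\chi$ and $f_{\psi\chi\psi^{-1}}$. So (\ref{eqn:conj}) holds. Proposition \ref{prop:central} now gives a homomorphism
\begin{gather}
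\phi:G\to\Bir(Y)
\end{gather}
whose image preserves the symplectic form. We will show that $G$ acts non-trivially on $\NS(Y)\otimes\QQ$.

Let $a,b\in\fS$ be distinct involutions, so that $c:=[a,b]$ has order three. Let $P$ be the primitive lattice spanned rationally by $\LL_\fS$, $H_0$ and the vector $w$ of Lemma \ref{lem:factor}. It contains $H$ and has rank at most $16$. So it has a lift, over $\fo$ say, by Lemma \ref{lem:lifts}. By Lemma \ref{lem:factor}, $a$ and $b$ are products of elements of $\cT\cap O_P$. Hence (\ref{eqn:comm}) and Proposition \ref{prop:indep} give
\begin{gather}\label{eqn:phic}
\phi(c)=\spe(\beta_z(c)).
\end{gather}

We can identify the right-hand side. The isometry $c$ extends to a Hodge isometry of $H^2(S_z,\ZZ)$ that fixes the ample class $H_0$. By the Torelli theorem for K3 surfaces it is induced by an automorphism of $S_z$. This extends to $\cS_\fo$ by \cite{MaMu}. So it acts on the open subscheme $\mathcal{U}\subset\cM^s_\fo$ of sheaves that are stable for each of $H$, $cH$ and $c^2H$. Call this automorphism $\tilde c$. By Lemma \ref{lem:walls} and Theorem \ref{thm:Y}, the complement of $\mathcal{U}$ in each fiber of $\cY_\fo$ contains at most one prime divisor.

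On $Y_z$ that divisor is $\Sigma$. The birational map $\tilde c$ preserves $\Sigma$ and the locus of sheaves that are not locally free, so it acts trivially on $A$. The Donaldson map is natural on $\mathcal{U}$, so $\tilde c_*\mu(x)\equiv\mu(cx)$ modulo $\Sigma$, and equality follows since both sides are orthogonal to $\Sigma$. Thus $\tilde c$ acts on (\ref{eqn:Rap}) as $c$, which means that $\tilde c=\beta_z(c)$. By (\ref{eqn:phic}), $\phi(c)$ is the restriction of $\tilde c$ to the special fiber.

For $x\in\LL_c$, extend the line bundle $\mu(x)$ to a line bundle $\mathcal{L}_x$ on the regular scheme $\cY_\fo$. Then $\tilde c_*\mathcal{L}_x$ and $\mathcal{L}_{cx}$ are isomorphic on the generic fiber of $\mathcal{U}$. So they are isomorphic on $\mathcal{U}$, because its special fiber is an integral principal divisor. Therefore
\begin{gather}
\phi(c)_*(\mathcal{L}_x|_Y)\equiv\mathcal{L}_{cx}|_Y
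\end{gather}
in $\NS(Y)$, modulo the class of at most one prime divisor. The map $x\mapsto\mathcal{L}_x|_Y$ is injective, and $(c-1)\LL_c$ has rank $12$. So $\phi(c)$ acts non-trivially on $\NS(Y)\otimes\QQ$.

Since $G$ is simple, $\phi$ is injective. The representation on $H^2_{\text{\'et}}(Y,\QQ_\ell)$ is non-trivial of dimension $24$, so it is the sum of the trivial representation and the irreducible one of dimension $23$. The same is true of $\LL\otimes\QQ_\ell$. Finally, the points of $Y$ at which every $\phi(g)$ is a local isomorphism form a $G$-stable open subset. Its complement has codimension at least two, because $G$ is finite and each $\phi(g)$ is an isomorphism in codimension one.
\end{proof}

\appendix

\section{Data}\label{sec:data}

We use the standard coordinates on $\LL$ (cf. \cite[Chapter 10]{CS}). So the $e_i$, for $i\in\Omega=\{1,\dots,24\}$, satisfy $(e_i,e_j)=\delta_{ij}/8$, and $e_C:=\sum_{i\in C}e_i$ for $C\subset\Omega$. In the table $O$ is an octad and $D$ is a dodecad of the Golay code, and the points are numbered so as to satisfy the stated conditions.

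\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{cll}
 & $G=M_{24}$ & $G=\Co_2$\\ \hline\hline
conditions & $|O\cap D|=6$,\ \ $1\notin O\cup D$,\ \ $2\in O\setminus D$ & $1,2\notin O$,\ \ $3,4\in O$\\ \hline
$u$ & $2e_\Omega$ & $4e_1-4e_2$\\
$v$ & $4e_1+2e_O-4e_2$ & $e_\Omega+4e_3$\\
$r$ & $2e_D$ & $4e_1+2e_O-4e_4$\\ \hline
\end{tabular}
\end{center}

All these vectors lie in $\LL$, and (\ref{eqn:gram}) follows by inspection. It remains to find $\fS$.

For $G=M_{24}$, the stabilizer of $D$ and $O$ is $S_6$. Its subgroup $A_6$ fixes both points of $O\setminus D$, and permutes the ten points outside $O\cup D$. So the stabilizer of the point $1$ has index at most ten in $A_6$. Every such subgroup contains a copy of $S_3$, and we take this for $\fS$.

For $G=\Co_2$, the subgroup of $M_{24}$ that preserves $O$ and fixes $1$ and $2$ is $2^3{:}L_3(2)$, acting on $O$ as the affine group. The stabilizer in it of $3$ and $4$ is $S_4$, and we take $\fS$ inside this.

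\end{document}
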